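# Symplectic exotic $S^2\times S^2$ and $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$, and exotic four-manifolds distinguished by slicing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct symplectic four-manifolds homeomorphic but not diffeomorphic to $S^2\times S^2$ and to $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$. Both homeomorphism types carry infinitely many irreducible smooth structures with nonzero Seiberg–Witten invariants. The spin examples admit free involutions. The quotients are exotic copies of a rational homology sphere $B$ with fundamental group $\mathbb Z/2$, and the figure-eight knot is slice in $B$ but in none of these copies.

## 1. Introduction

Write $S_0=S^2\times S^2$ and $S_1=\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$. Let $SW^0$ denote the small-perturbation Seiberg–Witten invariant. A four-manifold is *irreducible* if every splitting as a connected sum has a homotopy sphere as one of its two summands.

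**Theorem A.** *For $k\in\{0,1\}$ and $m\ge1$ there is a closed oriented smooth four-manifold $X_{k,m}$ with the following properties.*

1. *$X_{k,m}$ is homeomorphic to $S_k$.*
2. *$X_{k,1}$ has a symplectic form $\omega$ whose canonical class satisfies $K\cdot[\omega]>0$.*
3. *Among the characteristic classes of square $8$, $SW^0$ is nonzero on exactly one pair $\pm\kappa$, and $|SW^0(\kappa)|=m$.*
4. *$X_{k,m}$ is irreducible, and no nonzero class of square zero is represented by a smoothly embedded sphere or torus.*

*In particular, the $X_{k,m}$ are pairwise non-diffeomorphic as oriented manifolds. None is diffeomorphic to $S_k$, or to the connected sum of $S_k$ with a homotopy sphere.*

A knot is *slice* in a closed four-manifold if it bounds a smooth disk in the complement of an open ball. Let $B$ be Kawauchi's manifold, the quotient of the $0$-trace of the figure-eight knot by a free involution of its boundary [Ka, Le, LP]. It is a spin rational homology sphere with $\pi_1=\mathbb Z/2$.

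**Theorem B.** *Each $X_{0,m}$ has a free orientation-preserving involution whose quotient $W_m$ is homeomorphic to $B$. The figure-eight knot is slice in $B$ and is not slice in any $W_m$. The $W_m$ are pairwise non-diffeomorphic as oriented manifolds.*

### Previous results

The smallest simply connected exotic manifold previously known to be symplectic, or to have nonzero Seiberg–Witten invariants, is the exotic $\mathbb{CP}^2\#2\overline{\mathbb{CP}}{}^2$ of Akhmedov and Park [AP]. In signature zero the smallest such examples are Baykur's exotic $\#_3S_0$ and $\#_3S_1$ [Ba2], which improve on Baykur–Hamada [BH].

Nonstandard symplectic manifolds with the cohomology ring of $S_0$ appear in [Ak, FPS, LP]. Lidman and Piccirillo [LP] also found a cohomology $S_1$ with nonzero invariants. None of these is known to be simply connected. Baykur [Ba1] proved that two families of candidates are aspherical, and a claim of simple connectivity for the construction of [LP] has been withdrawn [Wu].

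Exotic four-spheres have recently been announced [OA], and exotic smoothings of $S_0$ and $S_1$ obtained by connected sum with homotopy spheres are announced in [HS]. Such sums have vanishing $SW^0$, so they differ from our examples. We use nothing from these works and make no claim about their consequences for slicing.

The main theorem of [LP] distinguishes $B$, by slicing the figure-eight knot, from a manifold with the same cohomology ring. The problem that motivates [LP] is to do this for a homeomorphic pair; it is Question 7.5 in [Ma]. Theorem B solves it. Earlier examples [MMP] restrict the homology class of the disk.

### Method

We take a bielliptic surface containing a nodal elliptic curve and a smooth elliptic curve that meet once. We remove both curves and form a twisted double of the complement. The result is a symplectic manifold with Euler characteristic $4$ and $b_1=1$. The main step, Theorem 5.3, shows that the complement of a Lagrangian torus in it has *solvable* fundamental group. Any surgery on that torus which kills $H_1$ therefore kills $\pi_1$.

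The gluing is a self-glued variant of the four-fold sum of McDuff and Symington [MS]; see also [FS]. Our curves lift to translates of the four elliptic curves in Hirzebruch's configuration [Hi]. The use of a twisted double and the slicing obstruction follow [LP], and the passage to infinite families follows [FPS].

Paths are composed from left to right.

## 2. A bielliptic surface

Put $\zeta=e^{2\pi i/3}$, $\mathcal O=\mathbb Z[\zeta]$ and $\tau=(\zeta-1)/3$. Let $\Lambda\subset\mathbb C^2$ be the lattice with basis
$$a=(1,1),\qquad b=(\zeta,\zeta),\qquad c=(0,3),\qquad z=(0,\zeta-1),$$
and define
$$s(w_1,w_2)=(\zeta w_1,\;w_2+\tau).$$
Regarding $\Lambda$ as a group of translations, we have
$$s^3=z,\qquad sas^{-1}=bz^{-1},\qquad sbs^{-1}=a^{-1}b^{-1}cz^2, \tag{2.1}$$
and $s$ commutes with $c$ and $z$. Hence $\Gamma=\langle\Lambda,s\rangle$ contains $\Lambda$ with index three, is generated by $a$ and $s$, and has $s^3$ in its center. It acts freely on $\mathbb C^2$, since $\tau\notin\mathcal O$. Set
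$$A=\mathbb C^2/\Lambda,\qquad Y=\mathbb C^2/\Gamma .$$
The surface $Y$ is flat Kähler, with $\chi(Y)=0$. It is spin because $3c_1(Y)=0$. By (2.1),
$$H_1(Y)=\mathbb Za\oplus\mathbb Zs,\qquad b=a+3s,\qquad c=3a. \tag{2.2}$$

### The curves

Let $C_0$ and $C_\infty$ be the images in $A$ of the lines $\{w_1=w_2\}$ and $\{w_1=0\}$. Put $C_1=sC_0$ and $C_2=s^2C_0$, and note that $sC_\infty=C_\infty$.

The lattice $\langle a,b\rangle$ of $C_0$ is complementary in $\Lambda$ to the lattice $\langle c,z\rangle$ of $C_\infty$. By (2.1) it is also complementary to the lattice of $C_1$. Applying $s$, we see that any two of the four curves meet in exactly one point.

Identify $C_0$ with $\mathbb C/\mathcal O$ by $w\mapsto(w,w)$. In $\mathbb C^2$ we have
$$s(1/3,\,1/3)=(\zeta/3,\,\zeta/3). \tag{2.3}$$
So the points $q_d=C_0\cap C_d$ are
$$q_\infty=0,\qquad q_1=\zeta/3,\qquad q_2=1/3 .$$
They are distinct, so the four curves have no triple point.

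The image $C\subset Y$ of $C_0$ is an immersed torus with one node, where $q_1$ is identified with $q_2$. The image of $C_\infty$ is an embedded torus $E=\mathbb C/\langle3,\tau\rangle$ with $\pi_1(E)=\langle c,s\rangle$. It meets $C$ once, at $q_\infty\in C_0$ and $0\in E$. Thus
$$U=Y\setminus(C\cup E)\qquad\text{has}\qquad\chi(U)=2 .$$

The point $q_*=(1-\zeta)/3$ satisfies $\zeta q_*-q_*=\zeta\in\mathcal O$. The line $\{w_1=q_*\}$ therefore descends to another embedded torus $E_*\subset Y$. It is disjoint from $E$ and meets $C$ once, at $q_*$. The normal bundles of $E$, of $E_*$ and of the immersion $C_0\to Y$ are flat, so they have degree zero.

### Two reflections

Define orientation-reversing affine involutions of $C_0$ and $E$, both denoted $r$, by
$$r(x_1+x_2\zeta)=(\tfrac13-x_1-x_2)+x_2\zeta,\qquad r(3x_1+x_2\tau)=-3x_1+x_2\tau ,$$
where $x_1,x_2\in\mathbb R/\mathbb Z$. On $C_0$, the map $r$ exchanges $q_\infty$ and $q_2$. It fixes $q_1$, $q_*$ and the barycenter $o=(1+\zeta)/9$ of the triangle with vertices $0,\,1/3,\,\zeta/3$. It permutes the three straight segments from $o$ to these vertices. On homology,
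$$r_*a=-a,\qquad r_*b=b-a,\qquad r_*c=-c,\qquad r_*s=s. \tag{2.4}$$
We call $q_\infty,q_1,q_2,q_*,o\in C_0$ and $0\in E$ the *marked points*.

## 3. The construction

Throughout, $\Sigma$ denotes $C_0$ or $E$, and angles lie in $\mathbb R/2\pi\mathbb Z$. Let $D_\epsilon$ be a disk with action-angle coordinates $(p,\alpha)$, where $0\le p<\epsilon$, and area form $dp\wedge d\alpha$.

**Lemma 3.1.** *There are a symplectic form $\omega$ on $Y$, translation-invariant area forms $\omega_\Sigma$, and symplectic immersions*
$$\nu_\Sigma:(\Sigma\times D_\epsilon,\ \omega_\Sigma+dp\wedge d\alpha)\to(Y,\omega)$$
*with the following properties.*

1. *On $\Sigma\times\{0\}$, the map $\nu_\Sigma$ is the natural map precomposed with a diffeomorphism isotopic to the identity relative to the marked points.*
2. *Near the marked points there are action-angle coordinates $(\rho,\theta)$ on $\Sigma$ in which $r(\rho,\theta)=(\rho,-\theta)$.*
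3. *At each node of $C\cup E$, the charts of the two branches are related by exchanging $(\rho,\theta)$ with $(p,\alpha)$. There are no other overlaps.*
4. *$E_*$ is symplectic, and meets the images of the $\nu_\Sigma$ in the fiber $\{q_*\}\times D_\epsilon$.*

*Proof.* At each of the three nodes of $C\cup E\cup E_*$, choose complex linear coordinates $(f_1,f_2)$ in which the branches are the axes. On a small ball centered at the node, replace the flat Kähler potential $|w|^2$ by the regularized maximum of $|w|^2$ and $\delta(1+|f_1|^2+|f_2|^2)$, with $\delta$ small. This gives a Kähler form $\omega$ for which the branches are the axes of a Darboux chart.

These charts trivialize the symplectic normal bundle of $\Sigma$ near the nodes. The trivializations extend over $\Sigma$ because the degree is zero. The symplectic neighborhood theorem, relative to the charts, gives product neighborhoods satisfying (3) and (4).

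Give $\Sigma$ the translation-invariant form $\omega_\Sigma$ of the same total area. Since $r$ reverses this form, there are affine Darboux coordinates at the marked points satisfying (2). By the disk theorem and Moser's argument, there is a symplectomorphism $(\Sigma,\omega_\Sigma)\to(\Sigma,\omega|_\Sigma)$ that matches these coordinates with those at the nodes and is isotopic to the identity relative to the marked points. Precompose with it and shrink $\epsilon$. ∎

### Gluing the faces

Compactify $U$ to a manifold with corners $\widehat Y$ by allowing $p=0$ while retaining the angle $\alpha$. Each of the two nodes gives a corner torus, with neighborhood $[0,\epsilon)^2\times T^2$. There are two open faces $\Sigma^\circ\times S^1$, where
$$C_0^\circ=C_0\setminus\{q_\infty,q_1,q_2\},\qquad E^\circ=E\setminus\{0\}.$$
We call them the $C$-face and the $E$-face.

Let $Y'$ be a second copy of $Y$, with the symplectic form $-\omega$. Primes denote objects in this copy.

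Fix $k\in\{0,1\}$. Choose a smooth map $h:C_0^\circ\to\mathbb R/2\pi\mathbb Z$ such that
$$h=k\theta\ \text{ near }q_\infty,\qquad h=k(\pi-\theta)\ \text{ near }q_2,\qquad h=0\ \text{ near }q_1\text{ and }q_* .$$
Such a map exists because the winding numbers sum to zero. If $k=0$, take $h\equiv0$. On $E^\circ$ always take $h\equiv0$.

Define $Z_k$ by gluing each closed face of $\widehat Y$ to the corresponding closed face of $\widehat Y'$ using
$$(w,\alpha)\longmapsto\bigl(r(w),\ \alpha+\pi+h(w)\bigr).$$
This identifies all four corner tori with one another. Call their image $\Theta$.

**Proposition 3.2.** *The space $Z_k$ is a closed smooth four-manifold with $\chi(Z_k)=4$, and $\Theta$ is an embedded torus. There is a symplectic form on $Z_k$ equal to $\omega$ on $U$ and to $-\omega$ on $U'$.*

*Proof.* Let $\phi_p$ be the local flow on $\Sigma^\circ$ of the vector field $V$ defined by $\omega_\Sigma(V,\cdot)=-dh$. Near $\{p=0\}$ in $\Sigma^\circ\times\mathbb R\times S^1$, put
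$$g(w,p,\alpha)=\bigl(r(\phi_p(w)),\ -p,\ \alpha+\pi+h(w)\bigr).$$
This extends the gluing map, and
$$g^*(\omega_\Sigma+dp\wedge d\alpha)=-(\omega_\Sigma-dp\wedge dh)-dp\wedge(d\alpha+dh)=-(\omega_\Sigma+dp\wedge d\alpha).$$
Use the coordinates of $\widehat Y$ for $p\ge0$, and use $g$ followed by the coordinates of $\widehat Y'$ for $p\le0$. This gives symplectic charts along the open faces. Near a puncture where $h=j\theta+\text{const}$, we have
$$g(\rho,\theta,p,\alpha)=\bigl(\rho-jp,\ -\theta,\ -p,\ \alpha+\pi+h(\theta)\bigr). \tag{3.1}$$

For a chart along $\Theta$, take coordinates $(x,y)$ near $0\in\mathbb R^2$, angles $(\xi,\eta)$, and the form $dx\wedge d\xi+dy\wedge d\eta$. Divide the plane into four sectors. Identify the part of the chart over each sector with a neighborhood of one corner by the following table. It lists $(p,\alpha)$ for each branch. Recall that $(\rho,\theta)$ for one branch is $(p,\alpha)$ for the other.

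| Row | Corner | Sector | First branch | Second branch |
|---|---|---|---|---|
| 0 | $C\cap E$ | $x\ge0,\ y\ge0$ | $q_\infty:\ (x,\ \xi)$ | $E:\ (y,\ \eta)$ |
| 1 | node of $C'$ | $x\le0,\ y\ge kx$ | $q_2:\ (-x,\ \xi+k\eta+\pi)$ | $q_1:\ (y-kx,\ -\eta)$ |
| 2 | node of $C$ | $x\le0,\ y\le kx$ | $q_2:\ (-x,\ \pi-\xi-k\eta)$ | $q_1:\ (kx-y,\ \pi-\eta)$ |
| 3 | $C'\cap E'$ | $x\ge0,\ y\le0$ | $q_\infty:\ (x,\ -\xi)$ | $E:\ (-y,\ \eta+\pi)$ |

Substitution in (3.1) shows that $g$ takes

- row 0 to row 1 at $q_\infty$, where $j=k$ and $h=k\eta$;
- row 2 to row 1 at $q_1$, where $h=0$;
- row 2 to row 3 at $q_2$, where $j=-k$ and $h=k\eta$;
- row 0 to row 3 on $E$, where $h=0$.

These are identities of affine functions of $(x,\xi,y,\eta)$. So the table defines a chart $D^2\times T^2$ around $\Theta$ that is smoothly compatible with the face charts. The sum of $dp\wedge d\alpha$ over the two branches is $dx\wedge d\xi+dy\wedge d\eta$ in rows 0 and 2, and its negative in rows 1 and 3. The forms therefore agree.

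The faces and $\Theta$ have Euler characteristic zero, so $\chi(Z_k)=2\chi(U)=4$. ∎

### A genus two surface and a Lagrangian torus

Near $q_*$ we have $h=0$, and $r$ fixes $q_*$. So the punctured tori $E_*\cap U$ and $E'_*\cap U'$ join along $\{q_*\}\times S^1$ to form a smooth symplectic surface $F$ of genus two. Nowhere zero normal fields of $E_*$ and $E_*'$ can be chosen constant near $q_*$ and matching under $dr$. Hence $F\cdot F=0$.

Let $\beta=\{x_1=\frac12\}\subset E^\circ$. This circle represents $s$ and is fixed pointwise by $r$. In the chart of the $E$-face,
$$T=\beta\times\{0\}\times S^1$$
is a Lagrangian torus disjoint from $F$. Put
$$\nu T=\{(x_1-\tfrac12)^2+p^2\le\delta^2\},\qquad M_k=Z_k\setminus\operatorname{int}\nu T .$$
On $\partial\nu T$, let $\mu_T$ be the meridian and let $\lambda$ be the $x_2$-circle, which is the Lagrangian push-off of $\beta$.

**Definition.** For $m\in\mathbb Z$, let $X_{k,m}$ be obtained from $M_k$ by attaching $(\text{solid torus})\times S^1_\alpha$ so that $\lambda+m\mu_T$ bounds a disk.

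All the $X_{k,m}$ have the Euler characteristic and signature of $Z_k$. For $m=\pm1$ the operation is a Luttinger surgery, so $X_{k,\pm1}$ has a symplectic form extending the one on $M_k$ [ADK].

## 4. The fundamental group of $U$

We use the theorem of Oka and Sakamoto [OS]: *if algebraic curves $D_1,D_2\subset\mathbb C^2$ of degrees $d_1,d_2$ meet in $d_1d_2$ distinct points, then*
$$\pi_1(\mathbb C^2\setminus(D_1\cup D_2))\cong\pi_1(\mathbb C^2\setminus D_1)\times\pi_1(\mathbb C^2\setminus D_2).$$

**Lemma 4.1.** *Let $\mathcal A$ be a locally finite union of complex lines in $\mathbb C^2$, in finitely many directions and without triple points. Let $\mathcal A_d$ be the union of the lines in direction $d$. Then*
$$\pi_1(\mathbb C^2\setminus\mathcal A)\to\prod_d\pi_1(\mathbb C^2\setminus\mathcal A_d)$$
*is an isomorphism.*

*Proof.* Meridians of $\mathcal A_d$ generate the $d$-th factor and are trivial in the others, so the map is onto. If $\mathcal A$ is finite, the two groups are abstractly isomorphic by [OS] and induction. A finite product of finitely generated free groups is Hopfian, so the map is then injective.

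In general, let $\gamma$ be a loop in the kernel, contained in a closed ball $\mathbb B$. Let $\mathcal F$ be the finite union of those lines that meet $\mathbb B$. By the finite case, $\gamma$ contracts in $\mathbb B'\setminus\mathcal F$ for some larger ball $\mathbb B'$. Only finitely many other lines meet $\mathbb B'$. It suffices to move them out of $\mathbb B'$ one at a time, by diffeomorphisms that fix $\mathbb B$ pointwise and preserve each remaining line.

Write such a line as $\{f=w_0\}$ with $f$ linear. The values of $f$ on the other parallel lines, and at crossings of two other lines, form a countable set not containing $w_0$. Choose a ray $w_0+tv$, $t\ge0$, that misses this set and the disk $f(\mathbb B)$. Move the line along the ray until it misses $\mathbb B'$.

At every time, a point of the moving line lies on at most one stationary line, and that line is transverse to it. Near such a point and time, choose a constant vector $V$ with $f(V)=v$, tangent to the stationary line if there is one. Away from the moving line choose $V=0$. Finitely many vectors suffice, because there are finitely many directions. A partition of unity gives a bounded time-dependent vector field that vanishes on $\mathbb B$. Its flow is the required diffeomorphism. ∎

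Choose a base point on the $C$-face above $o$. Identify $\pi_1(Y)$ with $\Gamma$ using the lift $(o,o)\in\mathbb C^2$. Put
$$G=\pi_1(\widehat Y)=\pi_1(U),\qquad N=\ker(G\to\Gamma),$$
and let $G_A=\pi_1(A\setminus\bigcup C_d)$ be the preimage of $\Lambda$ in $G$. From now on $d\in\{0,1,2,\infty\}$.

Each $C_d$ is a fiber of a projection $f_d$ from $A$ to an elliptic curve. Let $\Phi_d$ be the fundamental group of that curve punctured at $f_d(C_d)$. It is free of rank two, and $f_d$ induces a surjection $G_A\to\Phi_d$.

Apply Lemma 4.1 to the preimage of $\bigcup C_d$ in $\mathbb C^2$. It gives
$$N=N_0\times N_1\times N_2\times N_\infty ,$$
where $N_d$ is generated by the meridians of $C_d$. The group $N_d$ maps isomorphically onto $[\Phi_d,\Phi_d]$ and trivially to the other $\Phi_e$. Define
$$P_d=[N_d,G_A]\subset N_d .$$
This subgroup corresponds to $[[\Phi_d,\Phi_d],\Phi_d]$. Hence $N_d/P_d$ is cyclic, generated by any meridian of $C_d$. Since $s$ permutes the curves $C_d$, conjugation $\gamma\mapsto\tilde s\gamma\tilde s^{-1}$ by any lift $\tilde s\in G$ of $s$ acts by
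$$P_0\mapsto P_1\mapsto P_2\mapsto P_0,\qquad P_\infty\mapsto P_\infty. \tag{4.1}$$

Let $H=\pi_1(C_0^\circ\times S^1)$ be the group of the $C$-face. It maps to $G_A$. Let $\mu_0\in H$ be the central circle factor. For $d\ne0$, let $\mu_d$ be a loop around $q_d$ with $\alpha$ constant. By Lemma 3.1(3), each $\mu_d$ maps to a meridian of $C_d$. Define normal subgroups of $H$ by
$$R=\ker(H\to\pi_1(C_0)),\qquad R_d=[\langle\!\langle\mu_d\rangle\!\rangle,H]\quad(d\ne0).$$

**Lemma 4.2.** *For $d\neq0$, the image of $R_d$ in $G$ is $P_d$. The group $R$ maps into $N$ and onto $N/\prod_dP_d$.*

*Proof.* For $d\ne0$, the restriction of $f_d$ to $C_0$ is an isomorphism taking $q_d$ to the puncture. So $H\to\Phi_d$ is onto and takes $\langle\!\langle\mu_d\rangle\!\rangle$ onto $[\Phi_d,\Phi_d]$. The image of $R_d$ in $G$ therefore lies in $N_d$ and maps onto $[[\Phi_d,\Phi_d],\Phi_d]$. Thus it equals $P_d$. The second statement holds because $R$ is normally generated by the four $\mu_d$. ∎

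## 5. The fundamental group of $M_k$

Write $\Omega=\pi_1(M_k)=\pi_1(Z_k\setminus T)$.

**Lemma 5.1.** *The images of $G$ and $G'$ generate $\Omega$. There are elements $v,\tilde s\in G$ that both lift $s$, and elements $v',\tilde s'\in G'$ that lift $s'^{-1}$ and $s'$ respectively, such that in $\Omega$*
$$\tilde s=u\,\tilde s'\,u^{-1},\qquad\text{where } u=v'v. \tag{5.1}$$

*Proof.* The space $Z_k\setminus(T\cup\Theta)$ consists of $U$ and $U'$ joined along two connected hypersurfaces: the $C$-face and $(E^\circ\setminus\beta)\times S^1$. By van Kampen's theorem, its group is generated by $G$, $G'$ and a stable letter for the second hypersurface. Restoring $\Theta$ adds the single relation that its meridian is trivial. The meridian crosses the $E$-face exactly once, so this relation eliminates the stable letter.

Write a small meridian of $\Theta$ as $\delta_0\delta_1\delta_2\delta_3$, where $\delta_i$ crosses the sector in row $i$ of the table. It starts on the $E$-face. It then crosses the $C$-face near $q_\infty,q_1,q_2$ in that order, as labeled from $Y$. As labeled from $Y'$, these points are $q_2,q_1,q_\infty$.

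Join the base point to these three crossings by paths $\gamma_\infty,\gamma_1,\gamma_2$ in the $C$-face. Choose them to lie over the straight segments from $o$, except in small disks about the punctures. Put
$$v=\gamma_1\delta_2\gamma_2^{-1}\in G,\qquad v'=\gamma_\infty\delta_1\gamma_1^{-1}\in G' .$$
In $Y$, the loop $v$ runs from $o$ to $q_1$, changes branch, and returns from $q_2$ to $o$. By (2.3) it represents $s$. In $Y'$, the loop $v'$ runs from $o$ to $q_2$ and returns from $q_1$, so it represents $s'^{-1}$.

Let $\ell$ be a loop in $(E^\circ\setminus\beta)\times S^1$, based at the start of $\delta_0$, whose projection to $E$ represents $s$. Put
$$\tilde s=\gamma_\infty\delta_0^{-1}\,\ell\,\delta_0\gamma_\infty^{-1}\in G,\qquad \tilde s'=\gamma_2\delta_3\,\ell\,\delta_3^{-1}\gamma_2^{-1}\in G' .$$
In its own copy of $Y$, each of these loops runs from $o$ to $q_\infty$, around $E$, and back. Since $r_*s=s$, they represent $s$ and $s'$. Finally,
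$$v'v\,\gamma_2\delta_3\simeq\gamma_\infty\delta_1\delta_2\delta_3\simeq\gamma_\infty\delta_0^{-1},$$
which gives (5.1). ∎

**Lemma 5.2.** *The map $H_1(U)\to H_1(Y)$ is an isomorphism. The group $H_1(M_k)$ is infinite cyclic, generated by $\lambda$, and $\mu_T=0$ in it.*

*Proof.* The meridian of $C$ bounds the punctured torus $E_*\cap U$. The relation $\mu_\infty+\mu_1+\mu_2=0$ in the $C$-face then shows that the meridian of $E$ is also null-homologous in $U$. This proves the first statement.

By the decomposition in Lemma 5.1, $H_1(M_k)$ is the quotient of $H_1(Y)\oplus H_1(Y')$ by the relations coming from the two hypersurfaces. By (2.2) and (2.4), these are
$$a=-a',\qquad a+3s=3s',\qquad s=s' .$$
So $a=a'=0$, and the group is infinite cyclic on $s=\lambda$.

The same computation for $Z_k$ adds only the relation $c=-c'$. This reads $3a=-3a'$ and is redundant. Thus $H_1(M_k)\to H_1(Z_k)$ is an isomorphism, and $\mu_T=0$. ∎

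**Theorem 5.3.** *The group $\Omega$ is solvable.*

*Proof.* We repeatedly divide by abelian normal subgroups. Elements and subgroups keep their names when mapped to $\Omega$ or to its quotients.

**Step 1: the subgroups $P_d$.** The gluing of the $C$-faces preserves the central element $\mu_0$. It sends the loop around $q_d$ to a conjugate of the inverse of the loop around $r(q_d)$, multiplied by a power of $\mu_0$. Central factors do not affect commutators, so it takes $R_\infty,R_1,R_2$ to $R_2',R_1',R_\infty'$. By Lemma 4.2, in $\Omega$ we have
$$P_\infty=P_2',\qquad P_1=P_1',\qquad P_2=P_\infty'. \tag{5.2}$$

Now apply (4.1) in both copies, remembering that $v'$ lifts $s'^{-1}$:
$$uP_1'u^{-1}=v'(vP_1v^{-1})v'^{-1}=v'P_2v'^{-1}=v'P_\infty'v'^{-1}=P_2,$$
$$uP_2'u^{-1}=v'(vP_\infty v^{-1})v'^{-1}=v'P_2'v'^{-1}=P_1'=P_1 .$$
Together with (5.1), these give
$$P_0=\tilde sP_2\tilde s^{-1}=u\,\tilde s'P_1'\tilde s'^{-1}u^{-1}=uP_2'u^{-1}=P_1 .$$
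By (4.1), $P_0=P_1=P_2$. The two formulas for conjugation by $u$ then give $P_1'=P_2'$, and so $P_0'=P_1'=P_2'$. By (5.2), all eight subgroups equal a single subgroup $P$.

Both $G$ and $G'$ normalize $P$, so it is normal in $\Omega$. It is abelian because $P_0$ commutes with $P_1$.

**Step 2: the remaining meridians.** By Lemma 4.2, the image of $N$ in $\Omega/P$ is abelian and equals the image of $R$. The gluing takes $R$ to $R'$, so this is also the image of $N'$. It is therefore normal.

Let $Q$ be the quotient by it. Then $Q$ is generated by images of $\Gamma$ and $\Gamma'$. Write $t=s'$. By (2.4) and (5.1), the following relations hold in $Q$:
$$a=a'^{-1},\qquad b=b'a'^{-1},\qquad u=t^{-1}s,\qquad s=utu^{-1}. \tag{5.3}$$
In particular $L=\langle a,b\rangle=\langle a',b'\rangle$ is abelian and commutes with both $s^3$ and $t^3$. The group $Q$ is generated by $a$, $t$ and $u$.

**Step 3: reduction to $t^3=u^7=1$.** The last two relations of (5.3) give
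$$t^{-1}ut=u^2,\qquad s^3=(tu)^3=t^3u^7 .$$
Hence $u^7$ commutes with $L$. Consider the increasing union of cyclic groups
$$J=\bigcup_{j\ge0}\langle t^ju^7t^{-j}\rangle .$$
It is abelian, normalized by $t$, and centralized by $u$. The terms with $3\mid j$ exhaust $J$ and commute with $L$. So $J$ is normal in $Q$.

In $Q/J$, the element $s^3=t^3$ commutes with $s$, $t$ and $L$, so it is central. Divide by it and call the result $\overline Q$. In $\overline Q$ we have $s^3=t^3=u^7=1$.

**Step 4: the conjugates of $a$ commute.** By (2.1) and (5.3), in $\overline Q$ we have $b=sas^{-1}$ and $b'=ta^{-1}t^{-1}$. Thus
$$a=b'^{-1}b=(tat^{-1})(sas^{-1}),$$
and the two factors commute because they lie in $L$. Put $a_i=u^iau^{-i}$ for $i\in\mathbb Z/7$. Conjugating the last equation by $t^{-1}$ gives $t^{-1}a_0t=a_0a_1$ and $[a_0,a_1]=1$. Since $t^{-1}ut=u^2$, it follows that
$$t^{-1}a_it=a_{2i}a_{2i+1},\qquad[a_i,a_{i+1}]=1 .$$

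Apply the first formula three times. Since $t^3=1$, we get $a_0=a_0a_1\cdots a_6a_0$, that is,
$$a_0a_1\cdots a_6=1. \tag{5.4}$$
Apply it once, and then again, to $[a_0,a_1]=1$:
$$[a_0a_1,\ a_2a_3]=1,\qquad[a_0a_1a_2a_3,\ a_4a_5a_6a_0]=1. \tag{5.5}$$

By (5.4), the second relation of (5.5) says that $a_0$ commutes with $a_0a_1a_2a_3$. Hence $a_0$ commutes with $a_2a_3$. By the first relation, $a_1$ then commutes with $a_2a_3$, and hence with $a_3$. Conjugating by powers of $u$ gives $[a_i,a_{i+2}]=1$ for all $i$. Now $a_0$ commutes with both $a_2$ and $a_2a_3$, so it commutes with $a_3$. Thus $[a_i,a_{i+3}]=1$ for all $i$.

All seven $a_i$ therefore commute. They generate a normal subgroup of $\overline Q$. The quotient is an image of the solvable group
$$\langle t,u\mid t^3=u^7=1,\ t^{-1}ut=u^2\rangle$$
of order $21$. So $\Omega$ is solvable. ∎

**Corollary 5.4.** *Every $X_{k,m}$ is simply connected.*

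*Proof.* Its fundamental group is a quotient of $\Omega$, so it is solvable. By Lemma 5.2, the filling curve $\lambda+m\mu_T$ generates $H_1(M_k)$, so the group is also perfect. ∎

## 6. Homeomorphism types and the involution

Since $\chi(X_{k,m})=4$, we have $b_2(X_{k,m})=2$. A simply connected symplectic four-manifold has odd $b^+$. So $X_{k,1}$ has signature zero, and hence so do $Z_k$ and all the $X_{k,m}$. Thus
$$b^\pm(X_{k,m})=1,\qquad b_1(Z_k)=1,\qquad b^\pm(Z_k)=2 .$$

**Lemma 6.1.** *The manifold $X_{0,m}$ has a free orientation-preserving involution $\iota$ that preserves $F$ and acts by $-1$ on $H_2$. It is spin.*

*Proof.* When $k=0$, the map $g(w,p,\alpha)=(r(w),-p,\alpha+\pi)$ is an involution. So exchanging the two copies of $\widehat Y$ defines an involution $\iota$ of $Z_0$. In the face charts it equals $g$. In the corner chart the table shows that it is
$$(x,\xi,y,\eta)\mapsto(x,-\xi,-y,\eta+\pi).$$
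It is therefore smooth and free. It reverses the symplectic form, so it preserves orientation. It also preserves $F$ and $\nu T$.

On $\partial\nu T$, the map $\iota$ is translation by a half turn in both the $\mu_T$ and $\alpha$ directions. The translation action of a two-torus on itself extends over any solid torus filling. So $\iota$ extends to an involution of $(\text{solid torus})\times S^1_\alpha$. The extension is free because it moves $\alpha$.

The Lefschetz number of $\iota$ on $X_{0,m}$ is zero, so its trace on $H_2\cong\mathbb Z^2$ is $-2$. Hence $\iota_*=-1$. For a generic surface $S$, the finite set $S\cap\iota S$ carries a free involution. So $S\cdot S=-S\cdot\iota S$ is even. The intersection form is even, and $X_{0,m}$ is spin. ∎

**Lemma 6.2.** *The manifold $X_{1,m}$ is not spin.*

*Proof.* Suppose that $M_1$ has a spin structure. On the corner chart, compare it with the spin structure of the coordinate framing. The difference is a homomorphism $e:H_1(\Theta)\to\mathbb Z/2$.

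Since $Y$ is spin and $H_1(U)\cong H_1(Y)$, every spin structure on $U$ extends over $Y$. The same holds for $U'$. The spin structure of the polar framing of a punctured disk does not extend over the disk. Hence $e=1$ on the meridian of each branch at each corner.

Row 0 of the table has meridians $\partial_\xi$ and $\partial_\eta$. For $k=1$, row 1 has meridians $\partial_\xi$ and $\partial_\xi-\partial_\eta$. No homomorphism to $\mathbb Z/2$ is nonzero on all three of these classes. ∎

By Freedman's classification [Fr], $X_{k,m}$ is homeomorphic to $S_k$. This proves Theorem A(1).

## 7. Seiberg–Witten invariants

Let $X$ be simply connected with $b^+=b^-=1$. The zero-dimensional moduli spaces belong to the characteristic classes $\kappa$ with $\kappa^2=8$. For these classes no metric has an unperturbed reducible solution, so $SW^0_X(\kappa)$ is independent of the metric [Sz]. We use the following known results.

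* **Taubes' theorems** [T1, T2]. If $X$ is symplectic and $K\cdot[\omega]>0$, then $SW^0_X(K)=\pm1$. The inequality places small perturbations in Taubes' chamber. On a closed symplectic four-manifold with $b^+>1$, the spin$^c$ structure of the canonical class has invariant $\pm1$. Its twist by any nontrivial line bundle of $\omega$-degree zero has invariant $0$.
* **Adjunction** [KM]. If $SW^0_X(\kappa)\ne0$, then every embedded surface $S$ of genus $g\ge1$ and square zero satisfies $|\kappa\cdot S|\le2g-2$. The neck-stretching proof applies because the unperturbed equations have a solution for every metric.
* **Torus surgery** [MMS], used as in [FPS] when $b^+=1$. Fix a spin$^c$ structure on a torus exterior that is trivial on the boundary. Sum the invariants of its extensions over a filling. With consistent sign conventions, this sum is linear in the homology class of the filling curve.
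* **Blow-up formula** [KMT, Frø]. If $X=X_1\#X_2$, where $X_2$ has intersection form $\langle-1\rangle$, then $|SW^0_X|$ is invariant under reflection in the generator of $H^2(X_2)$.

*Proof of Theorem A(2).* In the symplectic manifolds $X_{k,\pm1}$ we have $K^2=2\chi+3\sigma=8$. The symplectic surface $F$ has genus two and square zero, so $K\cdot F=2$. The class of $F$ is nonzero and lies in the closure of the component of the positive cone containing $[\omega]$. Since $K^2>0$ and $K\cdot F>0$, the class $K$ lies in that component. Hence $K\cdot[\omega]>0$. ∎

*Proof of Theorem A(3).* Restrict the spin$^c$ structure of the canonical class of $Z_k$ to $M_k$. It is trivial on $\partial M_k$ because $T$ is a Lagrangian torus. By Lemma 5.2, the meridian of the core torus of the filling has infinite order in $H_1(M_k)$. So that core torus is null-homologous in $X_{k,m}$. The spin$^c$ structure therefore has a unique extension to $X_{k,m}$. Its class $\kappa_m$ satisfies $\kappa_m^2=8$ and $\kappa_m\cdot F=2$.

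The extensions to $Z_k$ differ by multiples of the Poincaré dual of $T$, which has $\omega$-degree zero. By Taubes' theorems their invariants sum to $\pm1$. The torus surgery formula gives
$$|SW^0_{X_{k,m}}(\kappa_m)|=|n+m|$$
for an integer $n$ independent of $m$. For $m=\pm1$, the class $\kappa_m$ is the canonical class, so $|n+1|=|n-1|=1$. Thus $n=0$, and the invariant has absolute value $|m|$.

In the even form, the only characteristic classes of square $8$ are $\pm(2,2)$. In the odd form they are $(\pm3,\pm1)$. In the odd case, $F^2=0$ and $\kappa_m\cdot F=2$ force $F=(\pm1,\pm1)$. The two classes other than $\pm\kappa_m$ then pair with $F$ to $\pm4$, so their invariants vanish by adjunction. ∎

*Proof of Theorem A(4).* Let $m\ge1$. A torus $S$ of square zero has $\kappa_m\cdot S=0$ by adjunction. Since $\kappa_m^2>0$, the orthogonal complement of $\kappa_m$ is negative definite, so $[S]=0$. The case of a sphere follows by adding a trivial handle.

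Suppose that $X_{k,m}=X_1\#X_2$ with neither summand a homotopy sphere. Then the summands have forms $\langle1\rangle$ and $\langle-1\rangle$. By the blow-up formula, all four classes $(\pm3,\pm1)$ have nonzero invariant. This contradicts (3). ∎

The integer $m$ is an oriented diffeomorphism invariant by (3). The connected sum of $S_k$ with any homotopy sphere contains a homologically essential sphere of square zero, so by (4) it is not diffeomorphic to $X_{k,m}$. This completes the proof of Theorem A.

## 8. Slicing

Fix $m\ge1$, and put $X=X_{0,m}$ and $W_m=X/\iota$.

**Lemma 8.1.** *The manifold $W_m$ is homeomorphic to $B$.*

*Proof.* It is oriented, with $\pi_1=\mathbb Z/2$ and $\chi=2$, so it is a rational homology sphere. We show that it is spin.

Let $e$ generate $H^1(W_m;\mathbb Z/2)$. Since $X$ is spin, the Gysin sequence of the double cover gives $w_2(W_m)\in\{0,e^2\}$. The involution reverses the orientation of $F$. So $\overline F=F/\iota$ is a nonorientable surface of Euler characteristic $-1$, and $e$ restricts to $w_1(\overline F)$. Hence
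$$\langle e^2,[\overline F]\rangle\equiv\chi(\overline F)\equiv1\pmod 2 .$$
The normal Euler number of $\overline F$ is $\frac12F\cdot F=0$, so Wu's formula gives $\langle w_2(W_m),[\overline F]\rangle=0$. Therefore $w_2(W_m)=0$.

Hambleton and Kreck [HK, Theorem C] proved that closed oriented four-manifolds with a given finite cyclic fundamental group are classified up to homeomorphism by the intersection form on $H_2/\text{torsion}$, the $w_2$-type and the Kirby–Siebenmann invariant. Both $W_m$ and $B$ are smooth spin rational homology spheres with fundamental group $\mathbb Z/2$, so they are homeomorphic. ∎

**Lemma 8.2.** *A knot with four-ball genus one and Arf invariant one does not bound a smooth disk in $X\setminus\operatorname{int}B^4$ whose homology class has square zero.*

*Proof.* Cap such a disk with a genus one surface in $B^4$. The result is a torus of square zero, which is null-homologous by Theorem A(4). Since $X$ is spin, the zero class is characteristic. Robertello's theorem [Ro] says that a knot bounding a disk in a characteristic class $\xi$ of a simply connected four-manifold has Arf invariant $(\xi^2-\sigma)/8$ modulo $2$. Here that number is $0$, a contradiction. ∎

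*Proof of Theorem B.* The figure-eight knot is slice in $B$, because its $0$-trace embeds in $B$ by construction.

Suppose that it is slice in $W_m$. The union of the removed ball and the slice disk is simply connected, so it lifts to two disjoint copies in $X$, exchanged by $\iota$. Let $\xi\in H_2(X)$ be the class carried by one copy. Then $\xi^2=-\xi\cdot\iota_*\xi=0$. The figure-eight knot has four-ball genus one and Arf invariant one, so this contradicts Lemma 8.2.

The homeomorphism statement is Lemma 8.1. The $W_m$ are pairwise non-diffeomorphic as oriented manifolds because their universal covers are. ∎

For links, the same obstruction applies in the simply connected setting.

**Corollary 8.3.** *The link formed by three zero-framed parallel copies of the figure-eight knot bounds disjoint smooth disks in punctured $S^2\times S^2$. It does not do so in punctured $X_{0,m}$ for any $m\ge1$.*

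*Proof.* The double of the $0$-trace of any knot is $S^2\times S^2$, and parallel copies of the core of the $2$-handle give the disks. In $X_{0,m}$, the classes of three disjoint disks would be pairwise orthogonal, since the linking numbers vanish. As $b_2=2$, one of them would have square zero, contradicting Lemma 8.2. ∎

## References

[Ak] A. Akhmedov, *Construction of symplectic cohomology $S^2\times S^2$*, Proc. Gökova Geometry-Topology Conference 2007, 36–48.

[AP] A. Akhmedov, B. D. Park, *Exotic smooth structures on small 4-manifolds with odd signatures*, Invent. Math. 181 (2010), 577–603.

[ADK] D. Auroux, S. K. Donaldson, L. Katzarkov, *Luttinger surgery along Lagrangian tori and non-isotopy for singular symplectic plane curves*, Math. Ann. 326 (2003), 185–203.

[Ba1] R. İ. Baykur, *Exotic $S^2\times S^2$ candidates that are just fake*, arXiv:2610.04634.

[Ba2] R. İ. Baykur, *Small exotic 4-manifolds with signature zero*, arXiv:2611.39081.

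[BH] R. İ. Baykur, N. Hamada, *Exotic 4-manifolds with signature zero*, arXiv:2305.10908.

[FPS] R. Fintushel, B. D. Park, R. J. Stern, *Reverse engineering small 4-manifolds*, Algebr. Geom. Topol. 7 (2007), 2103–2116.

[FS] R. Fintushel, R. J. Stern, *Pinwheels and nullhomologous surgery on 4-manifolds with $b^+=1$*, arXiv:1004.3049.

[Fr] M. H. Freedman, *The topology of four-dimensional manifolds*, J. Differential Geom. 17 (1982), 357–453.

[Frø] K. A. Frøyshov, *Compactness and gluing theory for monopoles*, Geom. Topol. Monogr. 15 (2008).

[HK] I. Hambleton, M. Kreck, *Cancellation, elliptic surfaces and algebraic structures on certain four-manifolds*, J. Reine Angew. Math. 444 (1993), 79–100.

[Hi] F. Hirzebruch, *Chern numbers of algebraic surfaces: an example*, Math. Ann. 266 (1984), 351–356.

[HS] *Homotopy four-spheres, projective planes, and circle surgery*, arXiv:2612.08655.

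[Ka] A. Kawauchi, *Rational-slice knots via strongly negative-amphicheiral knots*, Commun. Math. Res. 25 (2009), 177–192.

[KMT] D. Kotschick, J. W. Morgan, C. H. Taubes, *Four-manifolds without symplectic structures but with nontrivial Seiberg–Witten invariants*, Math. Res. Lett. 2 (1995), 119–124.

[KM] P. B. Kronheimer, T. S. Mrowka, *The genus of embedded surfaces in the projective plane*, Math. Res. Lett. 1 (1994), 797–808.

[Le] A. S. Levine, *A note on rationally slice knots*, New York J. Math. 29 (2023), 1363–1372.

[LP] T. Lidman, L. Piccirillo, *Distinguishing closed 4-manifolds by slicing*, arXiv:2505.14387.

[Ma] C. Manolescu, *From knots to four-manifolds*, arXiv:2601.05425.

[MMP] C. Manolescu, M. Marengon, L. Piccirillo, *Relative genus bounds in indefinite four-manifolds*, Math. Ann. 390 (2024), 1481–1506.

[MS] D. McDuff, M. Symington, *Associativity properties of the symplectic sum*, Math. Res. Lett. 3 (1996), 591–608.

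[MMS] J. W. Morgan, T. S. Mrowka, Z. Szabó, *Product formulas along $T^3$ for Seiberg–Witten invariants*, Math. Res. Lett. 4 (1997), 915–929.

[OS] M. Oka, K. Sakamoto, *Product theorem of the fundamental group of a reducible curve*, J. Math. Soc. Japan 30 (1978), 599–602.

[OA] OpenAI, *Exotic four-spheres detected by Khovanov homology*, preprint, 2026, as cited in arXiv:2607.15062.

[Ro] R. A. Robertello, *An invariant of knot cobordism*, Comm. Pure Appl. Math. 18 (1965), 543–555.

[Sz] Z. Szabó, *Exotic 4-manifolds with $b_2^+=1$*, Math. Res. Lett. 3 (1996), 731–741.

[T1] C. H. Taubes, *The Seiberg–Witten invariants and symplectic forms*, Math. Res. Lett. 1 (1994), 809–822.

[T2] C. H. Taubes, *More constraints on symplectic forms from Seiberg–Witten invariants*, Math. Res. Lett. 2 (1995), 9–13.

[Wu] B. J. Wuebben, *Toward an exotic $S^2\times S^2$ and an exotic $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$*, arXiv:2608.17267.
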